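# ON COVERING MOVES IN DIMENSION FOUR AND HIGHER

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a finite set of local moves relates any two connected simple coverings of $S^4$ of the same degree $d\ge5$, branched over surfaces with nodes and cusps, whose total spaces are diffeomorphic. This extends to all closed oriented smooth 4-manifolds the solution of the covering moves problem given by Bobtcheva and Piergallini for 3-manifolds and 4-dimensional 2-handlebodies.

The result comes from an equivalence theorem valid for every $n\ge4$. Two connected coverings of $S^n$ of the same degree $d\ge n+1$ have PL homeomorphic total spaces if and only if they are related by isotopy and by moves that replace balls with balls. By the same method, every closed connected oriented PL $n$-manifold is a simple $n$-fold covering of $S^n$. The bounds $n+1$ and $n$ are both sharp.

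## Introduction

A branched covering of a sphere is determined by its branching set, labeled with the monodromy. We address two questions about the resulting description of manifolds.

**Problem A.** *Do finitely many local moves on labeled surfaces account for all the ways in which a closed 4-manifold simply covers $S^4$?*

**Problem B.** *How many sheets are needed for every closed oriented $n$-manifold to cover $S^n$, and how many for this representation to be unique up to local moves?*

The 3-dimensional form of Problem A goes back to Fox and Montesinos. It was studied by Piergallini [Pi1, Pi2] in degree 3 and by Apostolakis [Ap] in degree 4. Bobtcheva and Piergallini [BP] then proved that the two Montesinos moves suffice in every degree $d\ge4$. They deduced this from an equivalence theorem for coverings of $B^4$ branched over ribbon surfaces, which concerns 4-dimensional 2-handlebodies up to 2-deformation. New proofs have since been given of the 3-dimensional theorem [Muk] and of the algebraic part of their work [BBDP]. These results do not reach closed 4-manifolds, and Mukherjea [Muk] records Problem A as open.

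Theorem 6.2.1 answers Problem A positively, with one finite set of moves for all degrees $d\ge5$. It also applies to coverings of $B^4$ relative to the boundary. There is no restriction on the handles, and the equivalence relation is diffeomorphism.

As for Problem B, Alexander [Al] showed that every closed oriented PL $n$-manifold covers $S^n$, with no control on the degree. Berstein and Edmonds [BE1] proved that the $n$-torus needs at least $n$ sheets. That $n$ sheets suffice was proved by Hilden, Hirsch and Montesinos [Hi, Hs, Mo1] for $n=3$, and by Piergallini [Pi2] for $n=4$ (see also [IP, PZ]). We know of no earlier bound for $n\ge5$. The existence of one for $n=5$ is raised in [Muk].

Theorem 5.3.1 states that $n$ sheets suffice in every dimension. Theorem 5.3.2 gives uniqueness for $d\ge n+1$, up to moves that change the covering only over a ball whose preimage is a union of balls. Proposition 5.4.1 shows that this fails for $d=n$.

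Both theorems rest on an operation that removes a sheet (Chapter 4). Suppose that the base is divided into cells having pairwise disjoint lifts. Delete the lifts and glue their boundaries together as they are glued in the base. The degree drops by one, and the total space only acquires summands $S^1\times S^{n-1}$. For coverings with mild singularities, such cells exist as long as the degree exceeds the dimension of the base. The new summands are removed by attaching bands to the branching set, and Chapters 2 and 3 show that this can be done consistently along a one-parameter family. So we may start from a covering, or a family of coverings, with many extra sheets, and remove them one at a time.

We add some comments on sources and limitations.

a) The theorem of [BP] for 3-manifolds is the base of an induction on the dimension. We do not reprove it.

b) The trick that supplies the extra sheets is Alexander's. The relation between bands and surgery is from [Mo2]. Lemma 4.1.1 adapts the coloring algorithm of Izmestiev, Klee and Novik [IKN, Theorem 3.1]. Lemma 2.1.2 is akin to Liedtke's computations for Galois closures of generic projections [Li]. Lemma 6.1.2 follows Whitehead's proof of the uniqueness of smooth triangulations. The 3-dimensional analog of Proposition 5.4.1 is due to Montesinos [Mo3].

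c) We prove that a finite list of moves exists in dimension 4, but we do not draw it. Intermediate surfaces may have nodes and cusps even when the given ones have none. In higher dimensions we obtain a finite list only under the hypothesis of Proposition 5.3.3.

d) We say nothing on whether diffeomorphic 2-handlebodies are 2-equivalent. Nor does Proposition 5.4.1 exclude a finite list of more general covering moves in degree 4.

## 1. Preliminaries

Manifolds and maps are PL, manifolds are oriented, and homeomorphisms preserve orientations. We use general position and regular neighborhoods as in [RS]. Unless otherwise stated, $n\ge4$, and $N$ is either $S^n$ or an $n$-dimensional cube, which we identify with $B^n$.

### 1.1. Branched coverings and moves

A *covering* $p:W\to N$ is a proper non-degenerate map of manifolds that preserves the orientation of every top simplex and satisfies $p^{-1}(\partial N)=\partial W$. It is an ordinary covering outside the codimension two branching set $B_p$. We consider $p$ up to homeomorphisms of $W$, and call it connected if $W$ is.

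A point of $W$ is *regular* if $p$ is a local homeomorphism there. The *defect* $\delta(y)$ of $y\in N$ is the degree of $p$ minus the number of regular points in $p^{-1}(y)$.

**Definition 1.1.1.** A covering is *mild* if the set $\{\delta\ge k\}$ has codimension at least $k$ for every $k$, and the same holds for its restriction to the boundary.

Mild coverings are simple, that is, their meridians act as transpositions. A *node* is the cone on a Hopf link with disjoint labels. A *cusp* is the cone on a trefoil labeled by the three transpositions of three sheets. Simple coverings branched over links are mild. So are those branched over surfaces that are locally flat except for nodes and cusps.

**Definition 1.1.2.** Let $B\subset\operatorname{Int}N$ be a ball near whose boundary $p$ is a product. Replace the induced covering $U\to B$ with a covering $U'\to B$ that agrees with it near $\partial B$. This is

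- a *covering move* if $U$ and $U'$ are homeomorphic relative to the boundary;
- a *ball move* if $U$ and $U'$ are disjoint unions of balls;
- a *loose move* if $U$ and $U'$ are disjoint unions of punctured spheres.

The move *involves $m$ sheets* if $m$ is the degree left after discarding the sheets that are trivial over $B$ both before and after. It is *small* if $m\le n+1$. We write $p\sim p'$ if $p$ and $p'$ are related by labeled isotopy and small ball moves, through mild coverings.

By the Alexander trick, a ball move is a covering move and is realized by a homotopy through coverings. This homotopy is the *trace* of the move. It is the cone on the evident covering of $\partial(B\times[0,1])$. The trace of a small ball move between mild coverings is mild.

For $n=3$, the Montesinos move (M1) inserts three half twists between strands labeled $(i\,j)$ and $(j\,k)$. The move (M2) inserts a full twist between strands with disjoint labels. Both are small ball moves, and their traces have a cusp and a node respectively.

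**Theorem 1.1.3** ([BP, Theorem 6.2.3]). *Two connected simple coverings of $S^3$ of the same degree $d\ge4$, branched over links, have homeomorphic total spaces if and only if they are related by labeled isotopy, (M1) and (M2).*

A *birth* adds to $B_p$ a small separate unknotted $(n-2)$-sphere labeled by a transposition. It takes the connected sum of two sheets. A *death* is the inverse operation.

The *standard* covering $S^n\to S^n$ of degree $m$ is branched over a trivial link labeled $(1\,2),\dots,(m-1\ m)$. It has a standard extension $B^{n+1}\to B^{n+1}$ branched over trivial disks.

### 1.2. Bounded coverings

The notions in this section are needed only to obtain finite lists of moves. *Bounded* means bounded in terms of $n$ and of the bounds on the data, independently of the degree and of the manifolds.

The *valence* of a triangulation is the largest number of simplices at a vertex. A covering of a convex region is *bounded* if its defect is bounded and, near every point, its branching set lies in a bounded number of affine subspaces of codimension two. Locally, the branching set is then a union of cells of a bounded hyperplane arrangement.

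**Lemma 1.2.1.** *Let $K$ be a finite complex of bounded valence and $X\subset|K|$ a polyhedron. Suppose that, near every point, $X$ meets each simplex in a union of cells cut out by a bounded number of hyperplanes. Then $X$ is a subcomplex of a subdivision of $K$ of bounded valence.*

*Proof.* The $r$-th edgewise subdivision of $K$ has valence bounded independently of $r$. For large $r$, each of its simplices lies in one of the given neighborhoods, and we attach to it the corresponding hyperplanes. Cut each open simplex by the hyperplanes attached to all simplices containing it. Then take a derived subdivision of the resulting complex of convex cells. ∎

## 2. Cords and bands

In this chapter $p:W\to N$ is a connected mild covering of degree $d$. We show that the result of attaching bands to $B_p$ is controlled by $\pi_1(W)$.

### 2.1. Cords

Fix a base point $*\notin B_p$, number its preimages, and put $G=\pi_1(N-B_p,*)$. A *cord* is a path from $*$ to a locally flat point of $B_p$ of defect 2, otherwise disjoint from $B_p$. The group $G$ acts on homotopy classes of cords.

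A cord $x$ has meridians $\mu_x^{\pm1}\in G$ and a label $(i\,j)$. Its lifts starting at $i$ and $j$ join to form a path in $W$, the *path of $x$*. All transpositions occur as labels, since the labels are closed under conjugation and generate a transitive group.

**Lemma 2.1.1.** *If $d\ge3$, every homotopy class of paths between distinct points of $p^{-1}(*)$ is represented by the path of a cord.*

*Proof.* If $x$ and $y$ have labels $(i\,j)$ and $(j\,k)$, then $\mu_xy$ has label $(i\,k)$ and its path is the product of those of $x$ and $y$. Meridians generate $G$, so any path from $i$ to $j$ is homotopic to a product of paths of cords. Merge consecutive factors as long as possible.

If more than one factor remains, they all involve only $i$ and $j$. Let $x$ be the first, and choose a cord $z$ labeled $(i\,k)$ with $k\ne j$. Split the path of $x$ into those of $z$ and $\mu_zx$. The other factors can now be absorbed into the second of these, one at a time, and a last merge concludes. ∎

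This proof works over any simply connected base, such as the complement of a ball in $N$.

Let $x$ and $y$ be cords with different labels that meet only at $*$. A regular neighborhood of $x\cup y$ is a ball $B^3\times B^{n-3}$ meeting $B_p$ in $T\times B^{n-3}$, where $T$ is a trivial 2-string tangle. Let $T'$ be the result of (M1) or (M2) on $T$. Replace $T$ by $T'$ over a smaller ball in $B^{n-3}$, and use the trace of the move in the radial direction around that ball.

We call this a *finger move*. It is a small ball move, and it creates an $(n-4)$-sphere of cusps or nodes. Its support is a thin neighborhood of an arc, so it can be kept off any given finite family of paths and homotopies.

After the move, $x$ and $y$ are homotopic to the standard cords of the Hopf link or of the trefoil. Hence

$$\mu_x^{\pm1}y=y\ \text{ for disjoint labels},\qquad \mu_x^{\varepsilon}y=\mu_y^{\varepsilon'}x\ \text{ for labels with one common index}.\tag{1}$$

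The signs $\varepsilon,\varepsilon'$ can be prescribed. Indeed, for $n\ge4$ the identification with the model can be chosen to match given orientations of the two meridians.

**Lemma 2.1.2.** *If $d\ge4$, two cords with the same label and homotopic paths become homotopic after finitely many finger moves.*

*Proof.* Call two cords equivalent if they become homotopic after finitely many finger moves. Different finger moves can be performed together, each avoiding the homotopies provided by the others. So this is a $G$-invariant equivalence relation. Let $Q$ be the set of classes and $Q_{ij}$ the subset with label $(i\,j)$. Up to inversion, the action of $\mu_x$ on $Q$ depends only on the class of $x$. The relations (1) hold in $Q$ with all signs.

If the labels of $x$ and $y$ have one common index, the classes $\mu_x^{\pm1}y$ and $\mu_y^{\pm1}x$ coincide. Denote this class by $x\circ y$, and note that $x\circ(x\circ y)=y$.

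The element $\mu_x^2$ fixes all classes whose label differs from that of $x$. It fixes the remaining ones too, since each can be written as $z\circ w$ with $z,w$ of other labels. Thus $x$ acts on $Q$ as an involution $\sigma_x$. Involutions with disjoint labels commute by (1). This gives

$$(x\circ y)\circ z=x\circ(y\circ z)\quad\text{for }x\in Q_{ij},\ y\in Q_{jk},\ z\in Q_{kl},\ \ i,j,k,l\text{ distinct}.$$

Choose $e_{1j}\in Q_{1j}$ and put $e_{jk}=e_{1j}\circ e_{1k}$. By associativity, $e_{jk}\circ e_{kl}=e_{jl}$ for all distinct $j,k,l$. So the bijections $Q_{ik}\to Q_{il}$, $y\mapsto y\circ e_{kl}$, are compatible, and they identify the sets $Q_{ik}$ ($k\neq i$) with one set $Y_i$.

A class $x\in Q_{ij}$ defines a bijection $Y_j\to Y_i$, $y\mapsto x\circ y$, which can be computed in $Q_{jk}$ for any $k\ne i,j$. This bijection determines $x$. Let $\rho_x$ be the involution of $Y=\bigsqcup_iY_i$ that exchanges $Y_i$ and $Y_j$ in this way and fixes all other points. Then

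$$\rho_x\rho_y\rho_x=\rho_{\sigma_xy}.$$

This is clear for disjoint labels. For labels with one common index it is associativity, computed with a fourth index. For equal labels it follows by writing $y=z\circ w$.

Take the Wirtinger presentation of $G$ given by a generic projection of $B_p$. Besides conjugation relations, it has one relation for each $(n-3)$-simplex of $B_p$, saying that a product of the meridians around that simplex is trivial. Let $\rho$ be the corresponding product of the $\rho_x$. It commutes with every $\rho_y$, because the relation acts trivially on $Q$. The simplex has defect at most $3<d$, so $\rho$ fixes some $Y_k$ pointwise. Since the $\rho_y$ carry $Y_k$ onto every $Y_i$, we get $\rho=\mathrm{id}$.

Therefore $G$ acts on $Y$, with $\mu_x$ acting as $\rho_x$. This defines a covering space of $W-p^{-1}(B_p)$ with fibers $Y_i$. It is trivial on the meridians of $p^{-1}(B_p)$, so it extends over $W$. Its holonomy along the path of $x$ is $\rho_x|_{Y_i}$. Hence the homotopy class of that path determines $x$ in $Q$. ∎

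### 2.2. Bands

Let $\alpha$ be an arc formed by two cords $(x,x')$ with the same label. Two lifts of $\alpha$ form a circle in $W$, the *circle of $\alpha$*. A regular neighborhood of $\alpha$ meets $B_p$ in two disks. Replacing them with a tube $S^{n-3}\times[0,1]$ along $\alpha$ gives a new mild covering, and we say that we have *attached a band*. The tube is not unique. Upstairs, $S^1\times B^{n-1}$ is replaced by $B^2\times S^{n-2}$, so $W$ changes by surgery on the circle of $\alpha$.

Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be a tuple in $\pi_1(W)$. Consider the systems of $k$ disjoint arcs whose circles are freely homotopic to the $\gamma_i^{\pm1}$. We denote by $\mathcal K(p,\gamma)$ the set of $\sim$-classes of coverings obtained by attaching bands along such a system.

**Lemma 2.2.1.** (a) *If $d\ge3$, such systems exist. If $W=W_0\,\#\,k(S^1\times S^{n-1})$ and the $\gamma_i$ are the cores of the summands, the resulting total space is $W_0$.*

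*If $d\ge4$, then moreover:*

(b) *every element of $\mathcal K(p,\gamma)$ can be obtained from any given system;*

(c) *$\mathcal K(p,\gamma)$ is unchanged if some $\gamma_i$ is conjugated, inverted, or replaced by $\gamma_i\gamma_j^{-1}$ with $j\ne i$;*

(d) *$\mathcal K(p,\gamma)$ is unchanged by small ball moves between mild coverings.*

*Proof.* (a) The arcs exist by Lemma 2.1.1. Homotopic systems of circles are isotopic, as $n\ge4$. Surgery on the core of $S^1\times S^{n-1}$ gives a sphere for any framing.

(b) Let $(x,x')$ and $(y,y')$ have freely homotopic circles. Dragging the midpoint of the first arc around $g\in G$ replaces it by $(gx,gx')$. So we may assume that all four labels are $(1\,2)$. If $u,u'$ are cords labeled $(1\,3)$, then $g=\mu_{u'}\mu_u$ multiplies the paths of $x$ and $x'$ by one loop at the point 1. This loop is arbitrary, by Lemma 2.1.1. The same can be done at the point 2.

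We can thus arrange that $x$ and $y$ have homotopic paths, and so do $x'$ and $y'$. By Lemma 2.1.2, after finger moves away from all the arcs, the two systems are homotopic, hence isotopic. Attach the bands and undo the finger moves.

(c) Use arcs $(x_i,e)$ and $(x_j,e')$ with $e'$ parallel to $e$. After attaching the band along the second, slide the end of the first along that band. The first arc becomes $(x_i,x_j)$.

(d) By Lemma 2.1.1, the arcs can be chosen outside the ball of the move. ∎

We write $F(x)$ for the free group on a tuple $x$.

**Lemma 2.2.2.** *Suppose that $\Pi=A*F(x)=A*F(y)$, with $x$ and $y$ finite. Then there are $a_i\in A$ such that $y$ can be transformed into $(x_ia_i)_i$ by permutations and the operations in Lemma 2.2.1 (c).*

*Proof.* We first claim that $x$ and $y$ are related by *elementary* operations: permutations, inversions, $z_i\mapsto z_iz_j$, and $z_i\mapsto z_ia$ with $a\in A$. It suffices to prove this after replacing $A$ by $A\times\mathbb Z^2$, which retracts onto $A$. So assume that $A$ is freely indecomposable and not cyclic.

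Let $E$ be the group generated by the elementary automorphisms, which fix $A$. By the theorem of Fouxe-Rabinovitch [FR] (see also [MM]), $\operatorname{Aut}\Pi$ is generated by $E$, by $\operatorname{Aut}A$, and by the conjugations of the factor $A$ by the $x_i$. These conjugations lie in $E\cdot\operatorname{Inn}\Pi$, and $\operatorname{Aut}A$ normalizes $E$. So the automorphism fixing $A$ and sending $x$ to $y$ has the form $e\alpha\iota$, with $e\in E$, $\alpha\in\operatorname{Aut}A$ and $\iota$ inner. Since $A$ is its own normalizer, $\alpha\iota$ fixes $A$ and conjugates the $x_i$ by an element of $A$. Hence $\alpha\iota\in E$, proving the claim.

Now let $r:\Pi\to A$ be the retraction that kills $y$. Replace each intermediate tuple $z$ by $(z_i\,r(z_i)^{-1})_i$. Each elementary operation becomes a composition of the allowed ones. ∎

## 3. Families of coverings

In this chapter $N$ is a cube. We study one-parameter families in which the total space changes only by connected sums of sheets, and we show that these changes can be canceled.

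### 3.1. Loose families

A *family* is a covering $P:Z\to N\times\mathbb R$ that is a product near $\partial N\times\mathbb R$, equals $p_0\times\mathrm{id}$ for $t\ll0$, and equals $p_1\times\mathrm{id}$ for $t\gg0$. Here $t$ is the last coordinate, called the *height*, which we also view as a function on $Z$. The coverings $p_0$ and $p_1$ are the *ends* of $P$. The *lower* and *upper links* of $x\in Z$ are the parts of its link where $t\le t(x)$ and $t\ge t(x)$.

**Definition 3.1.1.** A point $x$ is *ordinary* if $(Z,t)$ is a product near $x$. The family is *loose* if every other point $x$ satisfies two conditions:

- it has a star, with no horizontal edge at $x$, on whose simplices $P$ is linear;
- its lower and upper links are disjoint unions of punctured spheres.

Interior points of non-horizontal simplices are ordinary. If no edge at $x$ is horizontal, the lower link is a regular neighborhood of the subcomplex spanned by the lower vertices of the link, and similarly for the upper link.

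*Tilting* means replacing $t$ by $t+\lambda$, for a small linear function $\lambda$ on $N$. It preserves looseness. At ordinary points, $t+\lambda$ still increases along the lines of the product structure. At the finitely many other points, the lower vertices do not change. By tilting, we can give distinct heights to the vertices of any triangulation of a large compact part of $N\times\mathbb R$.

Suppose that each end of $P$ has a distinguished component. We call $P$ *faithful* if there are a wedge of circles $X$ and a map $X\times[0,1]\to Z$ whose restrictions to $X\times\{0\}$ and $X\times\{1\}$ are $\pi_1$-surjective maps into these components. Such a map can be pushed off balls. So faithfulness survives any modification of $Z$ inside disjoint balls.

**Lemma 3.1.2.** *The ends of a loose family are related by labeled isotopies and loose moves, one for each vertex $y$ of a triangulation. The move at $y$ involves at most $\delta(y)$ sheets. If $P$ is mild outside the vertices, the intermediate coverings are mild. If $P$ is bounded, the moves belong to a finite list.*

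*Proof.* Make $P$ simplicial and tilt. Between consecutive heights of vertices, $P$ is the trace of an isotopy of its slices. No simplex of positive dimension is horizontal, so slicing preserves codimensions, and hence mildness.

Around a vertex $y$, intersect a small homothetic copy of its star with a much thinner horizontal slab. We call the result the *box* of $y$. Outside the box, the family is a product through the slab. The total spaces over the bottom and the top of the box are the lower and upper links of the points of $P^{-1}(y)$. This gives the move.

Consider the labeled star of $y$, with its vertices marked as lower or upper. It determines the box and the covering over it, up to a simplicial isomorphism of derived subdivisions that is affine on heights. For bounded $P$, Lemma 1.2.1 lets us choose the triangulation so that there are only finitely many possibilities. ∎

**Lemma 3.1.3.** *A loose move between mild coverings involving $m$ sheets is a composition of births, isotopy, one ball move, and deaths. In the ball move, apart from trivial sheets, $U$ and $U'$ are single balls of degree $m$.*

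*Proof.* Discard the trivial sheets. By births on both sides, make $U$ and $U'$ connected. They are then punctured spheres with the same $k$ boundary components.

Choose $k-1$ points on $\partial B$, and labels at these points that join the boundary components in a tree. On each side, choose disjoint cords starting at these points with these labels. After an isotopy relative to $\partial B$, the two coverings agree on a regular neighborhood of the cords. Remove this neighborhood from $B$.

What remains is a ball. On each side, its preimage is a punctured sphere with a tree of arcs between the boundary components drilled out. Arcs are unknotted for $n\ge4$, so this preimage is a ball. ∎

**Lemma 3.1.4.** *Let a neighborhood of an ordinary point $x$ be subdivided into cones with apex $x$. Suppose that some of these are identified, preserving heights, with cones $T\subset\mathbb R^{n+1}$. Suppose that each $T$, or its complement, is a convex polyhedral cone with no horizontal face of positive dimension. If each $T$ is replaced by $\operatorname{Cl}(\mathbb R^{n+1}-T)$, the new lower and upper links of $x$ are disjoint unions of punctured spheres.*

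*Proof.* The link of such a convex cone is either bisected by the equator into two balls, or contained in an open hemisphere. In the first case, it is homeomorphic to its complement relative to the boundary, respecting the hemispheres. So the replacement changes nothing.

In the second case, replacing it by its complement adds to the level set $\{t=t(x)\}$ a sphere bounding a ball. The opposite replacement deletes the equator. Hence the new level set is a trivial link of $(n-1)$-spheres in an $n$-sphere. ∎

### 3.2. Cancelation of births and deaths

**Proposition 3.2.1.** *Let $P$ be a mild loose family of degree at least 4, with connected ends $p_i:W_i\to N$.*

(a) *If $P$ is faithful, then $p_0\sim p_1$. If $P$ is also bounded, the moves can be taken from a finite list.*

(b) *If the groups $\pi_1(W_i)$ are free with bases $\gamma^i$, then $\mathcal K(p_0,\gamma^0)=\mathcal K(p_1,\gamma^1)$.*

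*Proof.* Since $\delta\le n+1$, Lemmas 3.1.2 and 3.1.3 relate the ends by isotopies, small ball moves, births and deaths. A separate unknotted sphere can be moved out of the ball of any move. So we may perform all births first and all deaths last. Then $p_0^+\sim p_1^+$, where $p_i^+$ is obtained from $p_i$ by births.

Let $W^+$ be the total space of these two coverings. The trace of the whole sequence is obtained from $W^+\times[0,1]$ by attaching $n$-handles on both sides, so its fundamental group is $\pi_1(W^+)$. It differs from $Z$ only in the balls lying over the boxes.

Join each new sphere of $p_i^+$ to $B_{p_i}$ by an arc that misses the disks spanned by the spheres. The circles of these arcs form a tuple $x^i$ with

$$\pi_1(W^+)=\pi_1(W_i)*F(x^i).$$

By Lemma 2.1.1, we can multiply each circle by any element of $\pi_1(W_i)$ by changing its arc. Attaching bands along such arcs just absorbs the spheres. Hence $\mathcal K(p_i^+,x^i)=\{[p_i]\}$ for all these choices.

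In case (a), faithfulness says that $\pi_1(W_0)$ and $\pi_1(W_1)$ are conjugate in $\pi_1(W^+)$. Lemma 2.2.2 with $A=\pi_1(W_1)$, together with Lemma 2.2.1, gives $[p_0]=[p_1]$. The only moves used are finger moves and those supplied by Lemmas 3.1.2 and 3.1.3.

In case (b), apply the same lemmas with $A$ trivial to the bases $\gamma^i\cup x^i$. ∎

## 4. Removing a sheet

Here $X$ is a cube $N$ or the product $N\times\mathbb R$, and $\nu=\dim X$. Let $P:Z\to X$ be a mild covering of degree $D$. Let $C\subset\operatorname{Int}X$ be a parallelepiped in general position, so that $P$ is mild over $\partial C$. Put $V_0=\operatorname{Cl}(X-C)$, and suppose that $P$ has a section $s_0$ over $V_0$ consisting of regular points.

### 4.1. Cell systems

Finitely many affine functions in general position divide $C$ into convex cells $V_1,\dots,V_k$, on each of which one function is the largest. A *cell system* is such a division, together with regular sections $s_i$ over the $V_i$ such that $s_0(V_0),\dots,s_k(V_k)$ are pairwise disjoint.

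By general position, no face of positive dimension of $V_1,\dots,V_k$ is horizontal. Moreover,

$$\operatorname{codim}\{y:\ \delta(y)\ge h\text{ and }y\text{ lies in at least }j+1\text{ of }V_0,\dots,V_k\}\ge h+j.\tag{2}$$

**Lemma 4.1.1.** *If $D\ge\nu+1$, a cell system exists.*

*Proof.* Choose a hyperplane arrangement whose cells refine $C$ and, near $C$, refine a triangulation for which $P$ is simplicial. Over an open $k$-cell $\tau\subset C$, call *admissible* the regular sheets, except for $s_0$ when $\tau\subset\partial C$. There are at least $k+1$ of them, because $\delta\le\nu-k$ on $\tau$, and $\delta\le\nu-1-k$ if $\tau\subset\partial C$. They extend to disjoint regular sections over the open star of $\tau$.

View $\mathbb R^\nu$ as $\mathbb R^\nu\times\{1\}$. Homogenize the equations $h=0$ of the hyperplanes, and add the last coordinate to the list. The cones on the faces of the polytope $\{\sum|h|\le1\}$ cut out the cells of the arrangement. Truncate all faces of this polytope in order of increasing dimension, with rapidly decreasing depths. We get a simple polytope with one facet for each cell, which we call the *carrier* of the facet. It has two properties:

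(i) the cone on each facet lies in the open star of its carrier;

(ii) if $r$ facets meet, their carriers form a chain, and the largest has dimension at least $r-1$.

We now truncate further, preserving (i) and (ii). To each facet with carrier in $C$ we assign an admissible sheet over its carrier, so that facets that meet receive disjoint sections.

Treat the cells $\tau\subset C$ in order of increasing dimension. Number the admissible sheets over $\tau$ as $0,1,2,\dots$. The facets carried by proper faces of $\tau$ inherit numbers from their sections. Give the number 0 to the facet carried by $\tau$.

Call *dull* a set of $r\ge2$ meeting facets whose largest carrier is $\tau$ and whose numbers are all less than $r-1$. While dull sets exist, choose a maximal one $F$, say with $r$ elements. Truncate slightly the face in which its members meet. Give the new facet the carrier $\tau$ and the number $r-1$, which is available by (ii).

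The new meeting sets consist of the new facet and a set $S$ such that $S\cup F$ was a meeting set and $S\not\supset F$. So (i) and (ii) persist. The members of $F$ have numbers less than $r-1$. By maximality, every other numbered neighbor of the new facet has number at least $r$. Thus the new number differs from those of all its neighbors.

No new set is dull. Otherwise $S$ would have at least $r$ elements, and $S\cup F$ would be a dull set larger than $F$. Since the members of $F$ no longer meet, the process stops. At that point there is no dull pair, so the facet numbered 0 at the start also differs from its neighbors.

Finally, perturb the facets generically and intersect their cones with $C$. By (i), only facets with carriers in $C$ contribute. ∎

### 4.2. Cutting along a cell system

Remove from $Z$ the interiors of the sets $s_i(V_i)$, $0\le i\le k$. Then identify the points of their frontiers that have the same image in $X$. We call the resulting map $P':Z'\to X$ the *cut* of $P$.

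**Proposition 4.2.1.** (a) *$P'$ is a mild covering of degree $D-1$. The manifold $Z'$ is obtained from $Z$ by replacing $s_0(V_0)$ with a ball, and joining this ball by connected sums to the $k$ places $s_i(V_i)$.*

(b) *If $P$ is a loose family, so is $P'$.*

(c) *If $P$ is bounded, the results of any number of successive cuts have a common bound.*

*Proof.* (a) Shrink each $V_i$ slightly to $V_i'$. The space $C'=X-\bigcup_{i\ge0}\operatorname{Int}V_i'$ is a ball with $k$ holes. It is also a mapping cylinder neighborhood of the union of the frontiers of the cells. Using collars, we get

$$Z'\cong\Big(Z-\bigcup_{i\ge0}\operatorname{Int}s_i(V_i)\Big)\cup C'.$$

This proves that $Z'$ is the manifold described.

The map $P'$ is non-degenerate and preserves orientations, and a generic point has lost exactly one preimage. A point lying in $j+1$ cells loses $j+1$ regular preimages and gains one new preimage. Its defect is unchanged if $j\le1$ and increases by $j$ otherwise. So $P'$ is mild by (2).

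(b) Near a new point, $Z'$ is obtained from $\mathbb R^{n+1}$ by replacing the tangent cone of each cell with its complement. If the point lies over the interior of a face of positive dimension, it is ordinary, since that face is not horizontal. Otherwise Lemma 3.1.4 applies.

(c) A cut changes the germ of the branching set at $y$ only if $y$ lies in at least three cells. In that case it adds a bounded number of affine subspaces and raises $\delta(y)$. Since $\delta\le\nu$ throughout, this happens at most $\nu$ times at any point. ∎

## 5. Branched coverings of $B^n$ and $S^n$

We first treat coverings of spheres by spheres. This allows us to make arbitrary coverings and families mild, after which the two main theorems follow by removing sheets.

### 5.1. Coverings of spheres by spheres

**Proposition 5.1.1.** (a) *For $n\ge3$, every mild covering $S^n\to S^n$ is related by $\sim$ to the standard one.*

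(b) *For $n\ge4$, any two mild coverings $B^n\to B^n$ that agree near the boundary are related by $\sim$, relative to the boundary.*

*Proof.* Let $r:S^n\to S^n$ be mild of degree $m$. A regular neighborhood of $m-1$ cords labeled $(1\,2),\dots,(m-1\ m)$ is a ball over which $r$ is standard, and its preimage is a ball. So its complement is also a ball covered by a ball. Hence $r$ differs from the standard covering by one ball move. This proves (a) when $m\le n+1$, and shows that (b) implies (a).

For $n=3$, a singular vertex of the branching graph has a simple covering $S^2\to S^2$ of degree 3 as its link. Such coverings are standard, by the classical theorem of Lüroth and Clebsch (see [BE2]). So a small ball move replaces the vertex by trivial arcs, and (a) follows from Theorem 1.1.3.

We prove (b) for $n\ge4$, assuming (a) in dimension $n-1$, by induction on the degree $m$. We may assume $m\ge n+2$. Write $B$ for the base.

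The boundary covering is related by $\sim$ to the standard one. Inserting in a collar the trace of a small $(n-1)$-dimensional ball move, followed by its reverse, is a small ball move. Doing this repeatedly and shrinking $B$, we may assume that the boundary covering is standard. It then suffices to show that every mild extension $p:B^n\to B$ is related to the standard extension $p_{\rm st}$.

Near $\partial B$, the branching set consists of $m-1$ annuli. Compress them along disks spanning the trivial link. We get a covering $\hat p$ whose branching set is the union of that of $p_{\rm st}$ and a polyhedron inside a smaller cube $B'$. Over $B'$, it is the covering $p\cup p_{\rm st}:S^n\to S^n$ with $m$ trivially covering balls removed. The fundamental group of the total space of $\hat p$ is therefore free of rank $m-1$. We recover $p$ by attaching bands along $m-1$ arcs whose circles form a basis $\gamma^0$.

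By Lemma 4.1.1, $\hat p$ has a cell system $V_0,\dots,V_k$ over $B'$, with $s_0$ in the $m$-th sheet. Add a trivial sheet over $B'$ and take the product with $\mathbb R$. For a generic linear function $\lambda$ on $B'$, consider the cells

$$V_0\times\mathbb R,\qquad (V_i\times\mathbb R)\cap\{\lambda\le t\}\quad(i\ge1),\qquad (C\times\mathbb R)\cap\{\lambda\ge t\}.$$

Lift the last one to the new sheet, and the others by the $s_i$. These cells satisfy (2) and have no horizontal faces of positive dimension. By the proof of Proposition 4.2.1, cutting along them gives a mild loose family of degree $m$.

Near $\partial B'$ the new sheet takes the place of the $m$-th one, so the family extends over $B\times\mathbb R$ by $\hat p$. Its lower end is $\hat p$. Over $B'$, its upper end $\hat p_1$ is the disjoint union of a trivial $m$-th sheet and the cut of $\hat p$.

Let $B_1\subset B$ be a ball that contains $B'$ and the first $m-2$ disks of $p_{\rm st}$, and misses the last disk. Over $B_1$, the covering $\hat p_1$ consists of a trivial sheet and a connected covering of degree $m-1$. The total space of the latter is the connected sum of a ball with copies of $S^1\times S^{n-1}$. Their cores form a basis $\gamma^1$, which is realized by arcs in $B_1$.

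By Proposition 3.2.1 (b) and Lemma 2.2.1, $p$ is related by $\sim$ to a covering obtained by attaching bands along these arcs. That covering differs from $p_{\rm st}$ only over $B_1$, where both consist of a trivial sheet and a ball of degree $m-1$. The induction hypothesis concludes the proof. ∎

**Corollary 5.1.2.** *For $j\ge2$, every mild covering of $S^{j-1}$ by a disjoint union of spheres extends to a mild covering of $B^j$ by a disjoint union of balls. For $j\le3$, the branching set of the extension can be taken non-singular.*

*Proof.* For one sphere and $j\le3$, this is classical [BE2]. For one sphere and $j\ge4$, attach the traces of the moves given by Proposition 5.1.1 (a) to the standard extension. For several spheres, extend each separately and put the extensions in general position relative to a collar. ∎

### 5.2. Making the singularities mild

**Lemma 5.2.1.** (a) *A covering of a cube that is mild near the boundary can be made mild, without changing its degree, its total space, or its restriction near the boundary.*

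(b) *A loose family that is mild outside a compact subset of $\operatorname{Int}N\times\mathbb R$ can be made mild and loose, by tilting and by a modification over such a compact set. This preserves faithfulness and boundedness.*

*Proof.* Make the covering simplicial onto a triangulation $L$. In case (b), tilt so that the vertices have distinct heights. We treat the simplices $\sigma$ of $L$ in order of decreasing dimension. When we reach the $k$-simplices, the covering will be mild off the $k$-skeleton of $L$, and simplicial for a subdivision leaving that skeleton intact.

Star $\sigma$ at a generic interior point $\hat\sigma$. Let $\Delta$ be a very small homothetic copy of the cone $\hat\sigma*\operatorname{lk}\sigma$. Over $\partial\sigma*\Delta$, the covering is the join of the identity of $\partial\sigma$ with a covering of $\Delta$ by disjoint balls. This last covering is mild over $\partial\Delta$.

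If $\delta(\sigma)>\operatorname{codim}\sigma$, replace the covering of $\Delta$ by the extension given by Corollary 5.1.2, and take the join again. Triangulate the rest of the cone without subdividing $\operatorname{lk}\sigma$. This changes neither the total space nor the defect on $\partial\sigma$, and the covering becomes mild along the interior of $\sigma$. Treating all simplices proves (a).

For (b), treat only the simplices of positive dimension, and give the new vertices generic heights. Looseness then has to be checked only at vertices, and only at those lying over $\Delta$ or $\partial\sigma$.

The link of a vertex over $\Delta$ is a join with $\partial\sigma$. Since $\Delta$ is small, $\partial\sigma$ has both lower and upper vertices. So the lower vertices of the link span a cone, and so do the upper ones. Hence the lower and upper links are balls.

For a vertex $v$ over $\partial\sigma$, the whole of $\Delta$ lies on one side of the height of $v$. The homeomorphism between the old and new balls over $\Delta$ extends by joins to the links of $v$. It matches the lower subcomplexes and the upper subcomplexes, so the lower and upper links are unchanged.

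The family is now mild except at the vertices $y$ of $L$ with $\delta(y)>n+1$. The box of such a vertex carries a loose move between mild coverings. By Lemma 3.1.3 and Proposition 5.1.1 (b), this move is a composition of births, isotopies, small ball moves and deaths. Replace the covering over the box by the trace of this composition. Realize the births and deaths by linear models without horizontal edges. The result is mild and loose. It is faithful if the original family was, since $Z$ has changed only inside balls.

If the family is bounded, choose $L$ of bounded valence. Stars of simplices treated at the same stage have disjoint interiors, and there are at most $n+2$ stages. At each stage there are finitely many combinatorial types of labeled stars or boxes. Fixing one simplicial replacement for each type gives a bounded result. ∎

### 5.3. Representation and equivalence theorems

**Theorem 5.3.1.** *Let $n\ge4$ and $d\ge n$. If $W$ is a compact connected oriented $n$-manifold, every mild $d$-fold covering $q:\partial W\to S^{n-1}$ extends to a mild $d$-fold covering $W\to B^n$. In particular, every closed connected oriented PL $n$-manifold is a simple $n$-fold branched covering of $S^n$.*

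*Proof.* Extend $q$ as a product over collars. Extend it further to a simplexwise linear map from $W$ to the cube $N$, sending the remaining vertices to generic interior points. This map is non-degenerate. Suppose that it reverses the orientation of $e$ simplices. Replace each of them by the closure of the complement of its image in $N$.

We get a covering of degree $d+e$ whose total space is $W$ minus $e$ open balls. Near $\partial N$, it consists of $q\times\mathrm{id}$ and $e$ trivial sheets. Make it mild by Lemma 5.2.1.

Now cut $e$ times, using the trivial sheets as the sections $s_0$ and enlarging $C$ each time. This is possible because the degree is at least $n+1$ before each cut. By Proposition 4.2.1, we obtain a mild $d$-fold extension of $q$ with total space $W\,\#\,k(S^1\times S^{n-1})$ for some $k$. Lemma 2.2.1 (a) removes the summands.

For a closed manifold, remove $n$ open balls and let $q$ be the trivial covering. ∎

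**Theorem 5.3.2.** *Let $n\ge4$ and $d\ge n+1$.*

(a) *Two connected mild $d$-fold coverings $p_0,p_1$ of $S^n$ have homeomorphic total spaces if and only if $p_0\sim p_1$. The same holds, relative to the boundary, for mild coverings of $B^n$ that agree near the boundary.*

(b) *Two arbitrary connected $d$-fold coverings of $S^n$ have homeomorphic total spaces if and only if they are related by labeled isotopy and ball moves.*

*Proof.* Ball moves preserve the total space, so we need only prove the "only if" parts.

(a) Removing a small ball disjoint from both branching sets reduces the closed case to the relative one. So let $p_0,p_1:W\to N$ agree near $\partial W$. Triangulate $W$ so that both maps are linear on simplices. After an edgewise subdivision, they agree on all simplices within combinatorial distance 2 of $\partial W$.

Give $W\times\mathbb R$ the staircase triangulation with vertices $(v,i)$, $i\in\mathbb Z$. Send $(v,i)$ to $(p_0(v),i)$ for $i\le0$ and to $(p_1(v),i)$ for $i\ge1$. For $i=0,1$ and $v$ in no simplex meeting $\partial W$, move the vertex $(v,i)$ slightly along $v\times\mathbb R$. Perturb its image too, generically and at the same height.

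The linear extension is non-degenerate and preserves heights. It reverses the orientation of finitely many simplices, say $e$, all of whose vertices have been moved. Replace each of them by the closure of the complement of its image in $N\times\mathbb R$.

We get a family of degree $d+e$, whose ends are $p_0$ and $p_1$ together with $e$ trivial sheets. It is loose by Lemma 3.1.4. It is faithful, because its total space is $W\times\mathbb R$ modified inside balls. Make it mild by Lemma 5.2.1.

Cut $e$ times, using the extra sheets as the sections $s_0$. This is possible because the degree is at least $n+2$ before each cut. The cuts only modify balls and the outer parts of the extra sheets, so they preserve faithfulness. The result is a mild, loose, faithful family with ends $p_0$ and $p_1$. Proposition 3.2.1 (a) gives $p_0\sim p_1$.

(b) It suffices to relate any covering $p$ to a mild one by ball moves. Apply the first part of the proof of Lemma 5.2.1 (b) to $p\times\mathrm{id}$, treating only the simplices that meet the slab $0<t<1$. This set of simplices is closed under passing to cofaces. All lower and upper links remain balls, and the generic slices in the slab become mild. The moves given by Lemma 3.1.2 below such a slice are therefore the required ball moves. ∎

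**Proposition 5.3.3.** *In Theorem 5.3.2 (a), suppose that $p_0,p_1:W\to N$ are linear on the simplices of one triangulation of bounded valence. Then the final family in the proof can be taken bounded. Hence the moves can be taken from a finite list independent of $d$ and $W$.*

*Proof.* By Lemma 5.2.1 and Proposition 4.2.1 (c), it suffices to bound the initial family. Its local degrees are bounded by the valence. It remains to bound the number of singular points over a point $y$. Each of them lies in an open simplex of codimension at least 2.

Those lying in simplices with no moved vertex are singular points of $p_0\times\mathrm{id}$ or $p_1\times\mathrm{id}$. By mildness, there are at most $n/2$ of them. Consider the simplices containing the others. By general position, at most $(n+1)/2$ of these can have pairwise disjoint vertex sets. Since the valence is bounded, so is their total number. ∎

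### 5.4. Sharpness of the bounds

The bound in Theorem 5.3.1 is sharp by [BE1]. We show that the bound in Theorem 5.3.2 is sharp too.

**Proposition 5.4.1.** *There are two mild $n$-fold coverings of $S^n$ by $\#_{n+1}(S^1\times S^{n-1})$ that are not related by labeled isotopy and ball moves.*

*Proof.* Let $X$ be the wedge of the coordinate circles of the torus $\mathbb R^{n+1}/\mathbb Z^{n+1}$, and let $T$ be the $n$-skeleton of this torus. For an $n$-fold covering $p:M\to S^n$ and a map $g:M\to X$, define

$$p_!g:S^n\to T,\qquad p_!g(y)=\sum_{x\in p^{-1}(y)}\deg_x(p)\,g(x).$$

Consider the property that $p_!g$ is null-homotopic in $T$ for every $g$. It is invariant under isotopy. It is also invariant under ball moves, since a homotopy makes $g$ constant on each of the balls involved.

The property holds for the covering obtained from the standard one by $n+1$ births. Indeed, this extends to a covering of $B^{n+1}$ by a 1-handlebody, over which every $g$ extends.

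Now view $S^n$ as the boundary of the cube $[0,1]^{n+1}$, with coordinates $t_i$. Take $n+1$ copies of it. Remove from the $i$-th copy the interiors of the facets $t_i=0$ and $t_i=1$, and identify the boundary points that have the same image. As in Proposition 4.2.1, this gives a mild $n$-fold covering $p$ by $\#_{n+1}(S^1\times S^{n-1})$.

Let $g$ send the $i$-th copy to the $i$-th circle by $t_i$. Then $p_!g$ is the attaching map of the top cell of the torus. It is essential in $T$, because it lifts to a non-zero $n$-cycle in the universal cover of $T$. ∎

## 6. Covering moves for 4-manifolds

In this chapter $n=4$, so the PL and smooth classifications agree. We verify the hypothesis of Proposition 5.3.3 with a universal bound. Then we show that the intermediate branching sets can be kept in the class of surfaces with nodes and cusps.

### 6.1. Bounded triangulations

**Lemma 6.1.1.** *Up to isotopy, the simple coverings of a 4-cube branched over surfaces with nodes and cusps have a universal bound.*

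*Proof.* The defect is at most 4. Away from the vertices of a triangulation, the surface lies locally in two planes. The link of a vertex is an unknot, a Hopf link or a trefoil. So it can be transformed into a fixed polygonal model by a sequence of moves across triangles.

Replace a small cone neighborhood of the vertex by the trace of this sequence in a shell, followed by the cone on the model. The new surface is isotopic to the old one, and every point lies in a bounded number of its faces. No change is needed in a product collar of the boundary. ∎

**Lemma 6.1.2.** *Let $K_0$ and $K_1$ be triangulated compact 4-manifolds of bounded valence that coincide near the boundary and are homeomorphic relative to it. Then there is a homeomorphism, equal to the identity near the boundary, that sends the simplices of a subdivision of $K_0$ of bounded valence linearly into simplices of $K_1$.*

*Proof.* We use two standard results.

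- On a PL 4-manifold, a smoothing given near a closed subset extends to the whole manifold, uniquely up to diffeomorphism relative to that subset. This holds because $PL/O$ is 6-connected [HM].
- A close $C^1$ approximation of a smooth triangulation is a smooth triangulation, and secant maps on edgewise subdivisions converge in $C^1$ [Mun, §§8–9].

Close up both manifolds with the same cap, a mirror copy of $K_0$. Subdivide edgewise so that they coincide on a large combinatorial neighborhood of the cap. Order the vertices, in the same way on this neighborhood.

Smooth the handles of the second derived subdivision one index at a time. The extension problem for a handle depends only on the ordered complex within bounded distance of it, and on the choices already made there. So there are finitely many such problems. Fix one solution for each, together with a subdivision on whose simplices it is smooth.

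The two smoothings agree near the cap. Using Lemma 1.2.1 and uniqueness of smoothings, we obtain a smooth manifold $M$ and smooth triangulations $f_i:K_i\to M$, on subdivisions of bounded valence. The map $h=f_1^{-1}f_0$ is the identity near the cap.

Say that $h$ is *good* on an open set if it is PL there and the walls between its domains of linearity satisfy the hypothesis of Lemma 1.2.1. Cover $M$ by five compact sets, each contained in one possibly disconnected chart. Let $Y$ be one of them. Suppose that $h$ is good near $f_0^{-1}(E)$, where $E$ is compact and contains the cap. We extend this property to $E\cup Y$.

For a smooth triangulation $f$ and a cutoff function $\beta$ supported in the chart, put

$$f^\beta=f+(\beta\circ f)(f_r-f),$$

where $f_r$ is the secant map, in chart coordinates, on the $r$-th edgewise subdivision. For large $r$, this is a smooth triangulation of bounded valence that is $C^1$-close to $f$. It is linear on the simplices where $\beta\circ f=1$, and it equals $f$ wherever $f$ was already linear.

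Put $f_1'=f_1^\beta$, with $\beta=1$ on a neighborhood $O$ of $Y$. Let $\alpha$ be a cutoff function equal to 1 near $f_0^{-1}(E)$ and supported where $h$ is good. Put

$$f_0'=f_0+\alpha\,(f_1'\circ h-f_0).$$

This map is $C^1$-close to $f_0$ and, by Lemma 1.2.1, smooth on a subdivision of bounded valence. Finally, put $f_0''=(f_0')^{\beta'}$, with $\beta'=1$ near $Y$ and supported in $O$.

Near $f_0^{-1}(E)$, the map $f_0'=f_1'\circ h$ is already linear wherever $\beta'\ne0$. So $(f_1')^{-1}f_0''$ equals $h$ there. Near $Y$, both $f_0''$ and $f_1'$ are linear on the simplices of triangulations of bounded valence, so $(f_1')^{-1}f_0''$ is good there too.

After five rounds $h$ is good everywhere, and Lemma 1.2.1 concludes the proof. ∎

### 6.2. A finite set of moves

**Theorem 6.2.1.** *There is a finite set $\mathcal M$ of covering moves, each replacing a labeled surface with nodes and cusps in a 4-ball by another one, with the following property.*

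*For every $d\ge5$, two connected simple $d$-fold coverings of $S^4$, branched over surfaces with nodes and cusps, represent diffeomorphic oriented 4-manifolds if and only if they are related by labeled isotopy and moves in $\mathcal M$. The same holds, relative to the boundary, for coverings of $B^4$ that agree near the boundary.*

*Proof.* Covering moves preserve the total space. For the converse, it suffices as before to consider coverings of a cube. By Lemmas 6.1.1 and 1.2.1, both branching sets are subcomplexes of one triangulation of bounded valence. Lift it to the two total spaces and apply Lemma 6.1.2. Proposition 5.3.3 then gives a bounded, mild, loose, faithful family joining the two coverings. All bounds are universal.

Triangulate this family with bounded valence and tilt. Apply the replacement in the proof of Lemma 5.2.1 once more, now to the triangles of defect 3, using extensions with non-singular branching set. The slices are then branched over surfaces that are singular only where they cross edges of the triangulation.

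Call such a singular point *exceptional* if it is not a node or a cusp. The star of the edge identifies a neighborhood of this point with one of finitely many model cones, of defect at most 4. Up to isotopy, this identification is constant along the edge.

The proof of Proposition 3.2.1 only adds separate spheres, bands and finger moves, and these create no exceptional points. So the two coverings are related by isotopies and by ball moves from a finite list. Every exceptional point carries an identification with a model, which is respected by the isotopies and prescribed by the moves. It remains to resolve the exceptional points.

For each model cone, fix points on its boundary and labels at these points with the following property. Adding to the cone the neighborhoods of cords that start at these points, with these labels, gives a ball covered by one ball of degree 4 and trivial sheets. The boundary of this ball carries a 4-fold covering $S^3\to S^3$ branched over a link. By Theorem 1.1.3, it extends to a covering $B^4\to B^4$ branched over a surface with nodes and cusps. Fix one such extension.

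Given a covering in the sequence, choose disjoint cords for all its exceptional points and substitute the fixed extensions. The result is branched over a surface with nodes and cusps. The first and last coverings have no exceptional points, so they are unchanged.

To compare two choices of cords, fix for each model a second set of starting points, disjoint from the first, and a corresponding extension. If disjoint cords of both kinds are given, switching between the two resolutions is a covering move. It takes place in the union of the cone and the neighborhoods of all these cords, which is a ball of one of finitely many labeled types. Put these moves in $\mathcal M$. Any two choices of the first kind are related by them, through a choice of the second kind disjoint from both.

Finally, consider a ball move in the sequence. For the exceptional points outside its ball, choose cords outside the ball. For those inside, before or after the move, choose cords that reach the boundary of the ball along fixed arcs and then stay outside it. Cords with the required labels exist by Lemma 2.1.1.

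The two resolved coverings then differ by a covering move, in the ball enlarged by the outer parts of the cords of the inner points. There are finitely many labeled types of such moves, and adding them to $\mathcal M$ completes the proof. ∎
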